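# The spectra of one-dimensional Schrödinger operators with smooth bounded potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed sets are spectra of $-d^2/dx^2+V$ with $V$ bounded together with all its derivatives. We also determine which sets are spectra of almost periodic potentials in this class. Both answers involve only logarithmic capacity.

## 1. Introduction

Let $C_b^\infty$ be the class of real smooth functions on $\mathbb R$ that are bounded together with all their derivatives. Let $H_V=-\partial_x^2+V$ act in $L^2(\mathbb R)$, and let $L_V$ be the Dirichlet operator in $L^2(0,\infty)$. We ask which sets occur as spectra. The following was known.

- **Necessary conditions.** Eichinger and Lukić [EL] proved that for uniformly locally integrable $V$, the set $E=\sigma_{\rm ess}(L_V)$ is non-polar and *Akhiezer–Levin*. The latter means that the Martin function $M_E$ of $\mathbb C\setminus E$ at infinity can be normalized by $M_E(z)\sim\sqrt{-z}$ as $z\to-\infty$. They also proved a two-term expansion of $M_E$.
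- **Special classes.** Spectra were characterized for periodic potentials by Marchenko and Ostrovskii [MO], and for superexponentially approximated limit-periodic potentials by Pastur and Tkachenko [PT].
- **Sufficient conditions.** Homogeneous sets of finite total gap length are almost periodic spectra, by Sodin and Yuditskii [SY]. Limits of soliton potentials realize sets containing a half-line [Lu, Ma, GKZ]. All these sets, like those in the previous item, have positive measure.
- **Thin examples.** Following Avila [Av], continuous limit-periodic potentials were constructed whose spectra have zero Hausdorff dimension [DFL] and zero lower box dimension [DFG]. These constructions do not prescribe the spectrum. See [DF] for a survey.

We solve the problem for the whole class $C_b^\infty$. Write $\operatorname{cap}$ for logarithmic capacity, and extend $M_E$ subharmonically to $\mathbb C$.

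**Theorem 1.** *For a closed set $E\subset\mathbb R$ that is bounded below, the following are equivalent.*

- (a) *$E=\sigma(H_V)$ for some $V\in C_b^\infty$.*
- (b) *$E=\sigma_{\rm ess}(L_V)$ for some $V\in C_b^\infty$.*
- (c) *$E$ is an Akhiezer–Levin set, and $M_E(\lambda)=O(\lambda^{-N})$ as $\lambda\to+\infty$ for every $N$.*
- (d) *For every $N\ge1$,*
$$\liminf_{\lambda\to+\infty}\lambda^N\operatorname{cap}\big(E\cap[\lambda,\lambda+\lambda^{-N}]\big)>0 .$$

**Theorem 2.** *Such a set $E$ equals $\sigma(H_V)$ for an almost periodic $V\in C_b^\infty$ if and only if (d) holds and $\operatorname{cap}(E\cap I)>0$ for every open interval $I$ meeting $E$. In that case $V$ can be chosen limit-periodic.*

In particular, the non-polarity theorem of [EL] is essentially optimal.

**Corollary 3.** *There is a limit-periodic $V\in C_b^\infty$ such that every bounded part of $\sigma(H_V)$ can be covered by $O\big(\log\frac1\epsilon\,(\log\log\frac1\epsilon)^2\big)$ intervals of length $\epsilon$. No bounded potential achieves $O(\log\frac1\epsilon)$.*

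The proof also gives a potential with $s$ bounded derivatives if (d) holds for a single $N\ge C(s+1)$, where $C$ is absolute. We do not determine the optimal condition for finite smoothness.

**Method.** Suppose that a potential built from infinitely many solitons has the correct spectrum below a threshold $R$. We raise the threshold to $R'$ and replace the continuum $[R,R']$ by dense rows of solitons with energies in $E$. Summing over the new solitons produces a theta function. For random phases, Riemann's formula expresses its relevant increments as sums with independent signs. Hence the potential barely changes.

The passage from soliton sums to theta functions is in the spirit of Venakides [Ve]. We also use Onsager's smearing of charges [On] and a sequence from Pöschel's work on discrete operators [Pö].

Standard potential theory is used as in [AG] and [Si, Appendix A]. The letters $c,C$ denote positive constants, which are absolute from Section 3 on.

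## 2. Necessity

**(a) or (b) implies (c).** Let $u(x,z)$ be the Dirichlet solution. We have $E\supset\sigma_{\rm ess}(L_V)$. By [EL, Theorems 1.1, 1.3 and Lemma 2.7], $E$ is Akhiezer–Levin and
$$M_E(z)\le\liminf_{x\to\infty}x^{-1}\log|u(x,z)|\qquad(z\notin\mathbb R).$$

Solving recursively for real $m_j\in C_b^\infty$, we obtain $m=ik+\sum_{j=1}^Nm_j(ik)^{-j}$ with $\partial_xm+m^2=V-k^2+O(k^{-N})$ as $k\to+\infty$. The matrix $\begin{pmatrix}1&1\\ m&\bar m\end{pmatrix}$ transforms the eigenvalue equation into a first-order system with matrix
$$\operatorname{diag}(m,\bar m)+O(k^{-N}+|z-k^2|).$$
Also $2\operatorname{Re}m=-\partial_x\log\operatorname{Im}m+O(k^{-N})$. Hence $M_E(z)\le C_N(k^{-N}+|z-k^2|)$. Averaging over $|z-k^2|=k^{-N}$ gives (c).

**(c) implies (d).** Translate so that $\min E=0$, and put $\phi(k)=M_E(k^2)$. Then $\phi(k)-|\operatorname{Im}k|$ is the Poisson integral of a bounded, rapidly decreasing function. Let $k_0\to+\infty$ and $\epsilon\asymp k_0^{-N}$. Then $\phi(k)=|\operatorname{Im}k|+o(\epsilon)$ for $|k-k_0|\le2\epsilon$. By Jensen's formula, the Riesz measure $n$ of $\phi$ satisfies
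$$\int\log^+\frac t{|k-k'|}\,dn(k')=\frac{2t}\pi+o(\epsilon)\qquad(t\le\epsilon,\ k\in[k_0-\epsilon,k_0+\epsilon]).$$
Comparing $t=\epsilon$ with $t=\epsilon/2$ shows that this interval has mass at least $c\epsilon$. The normalized restriction of $n$ to it therefore has energy at most $\log(1/\epsilon)+C$. So $\{k:k^2\in E\}$ meets the interval in capacity at least $c\epsilon$. Squaring gives (d).

**Almost periodic potentials.** The density of states has support $\sigma(H_V)$, and it is the Riesz measure of the nonnegative subharmonic Lyapunov exponent [JM, AS]. It therefore gives no mass to polar sets. This proves necessity in Theorem 2.

## 3. Infinite soliton systems

Fix a *threshold* $R\ge1$. Put $\kappa(z)=\operatorname{Re}\sqrt{R-z}$. Let $G$ be the Green function of $\mathbb C\setminus[R,\infty)$, extended by zero, so that
$$G(z,t)=\log\frac{(\kappa(z)+\kappa(t))^2}{|z-t|}\qquad(z,t<R).$$
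We abbreviate $\kappa_\nu=\kappa(z_\nu)$ and $G_{\nu\mu}=G(z_\nu,z_\mu)$.

For finitely many distinct $z_\nu\in[0,R)$ and real $t_\nu$, the multi-soliton potential is $V=R-2\partial_x^2\log\tau$, where
$$\tau(x)=\sum_{s_\nu\in\{0,1\}}\exp\Big(\sum_\nu(2\kappa_\nu x+t_\nu)s_\nu-\sum_{\nu\ne\mu}G_{\nu\mu}s_\nu s_\mu\Big).\tag{1}$$
The last sum is over ordered pairs. We use two classical facts.

**(F1)** [KM] We have $\sigma(H_V)=\{z_\nu\}\cup[R,\infty)$. Also $\partial_{t_\nu}\partial_x\log\tau=\psi_\nu^2$, where $\psi_\nu$ is the normalized eigenfunction at $z_\nu$.

**(F2)** [Lu, Ma] We have $\|\partial_x^jV\|_\infty\le C_jR^{1+j/2}$ for $j\ge0$, regardless of the number of solitons.

For real $z\notin\{z_\nu\}$, let $\tau_{z,p}$ be obtained by replacing $t_\nu$ with $t_\nu-2pG(z,z_\nu)$. Then
$$|\partial_x\log(\tau_{z,p}/\tau)|\le2\kappa(z)\qquad(|p|\le1).\tag{2}$$
This is trivial for $z\ge R$. For $z<R$, (F1) shows that $\partial_x\log\tau_{z,p}$ decreases in $p$. Adding a soliton at $z$ gives the function $\tau+e^{2\kappa(z)x+t}\tau_{z,1}$. Monotonicity in $t$ then yields $\partial_x\log\tau\le2\kappa(z)+\partial_x\log\tau_{z,1}$. The same inequality applied to $\tau_{z,-1}$ completes the proof of (2).

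We also use the Landau–Kolmogorov inequality. If $\phi$ has oscillation $\epsilon$ on an interval of length 2, then on that interval
$$\|\partial^j\phi\|_\infty\le C_j\big(\epsilon+(\epsilon\|\partial^{2j}\phi\|_\infty)^{1/2}\big).\tag{3}$$

A *system* is a countable family of solitons $\nu$ with distinct energies $z_\nu\in[0,R)$, locally finite positions $y_\nu\in\mathbb R$, and phases $\theta_\nu\in\mathbb R$. Put $s^y_\nu=\mathbf 1[y_\nu<y]$. A *state* is a $\{0,1\}$-valued family $s$ that differs from $s^0$ in finitely many places. Define
$$\Phi_\nu(s,x)=\kappa_\nu(x-y_\nu)+\theta_\nu-\sum_{\mu\ne\nu}G_{\nu\mu}(s_\mu-s_\mu^{y_\nu}).$$
Given a base point $x_0$, write $q=s-s^{x_0}$ and set
$$\log w(s,x)=2\sum_\nu q_\nu\Phi_\nu(s^{x_0},x)-\sum_{\nu\ne\mu}G_{\nu\mu}q_\nu q_\mu,\qquad\tau(x)=\sum_sw(s,x)\ge1 .$$
Raising $s_\nu$ from 0 to 1 adds $2\Phi_\nu(s,x)$ to $\log w$. Changing $x_0$ thus adds an affine function to $\log\tau$. So $V=R-2\partial_x^2\log\tau$ does not depend on $x_0$.

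A system is *$T$-tame* if the following two conditions hold.

**(T1)** We have $R\le T$, $z_\nu\le R-1/T$ and $|\theta_\nu|\le T$. Each unit interval contains at most $T$ positions, counted with multiplicity.

**(T2)** There are numbers $c_\nu\ge1/T$ such that, for all intervals $I\ni y_\nu$ and all $\mu\neq\nu$,
$$\sum_{\mu'\ne\nu,\ y_{\mu'}\in I}G_{\nu\mu'}\le(\kappa_\nu-c_\nu)|I|+T,\qquad G_{\nu\mu}\le\tfrac13(c_\nu-1/T)|y_\nu-y_\mu|+T.$$

Put $|q|=\sum|q_\nu|$ and $\|q\|=\sum|q_\nu|(1+|y_\nu-x_0|)$. By (T1), $|q|^2\le CT\|q\|$.

**Lemma 4.** *In a $T$-tame system, for $|x-x_0|\le1$ and $A\ge0$,*
$$\sum_sw(s,x)\,e^{A|q|+\|q\|/(2T)}\le\exp\big(CT^2(T+A)^2\big).$$

*Proof.* If $q_\nu\neq0$, the first inequality in (T2) gives $2q_\nu\Phi_\nu(s^{x_0},x)\le6T-2c_\nu|y_\nu-x_0|$.

For $\nu\in\operatorname{supp}q$, choose another index $\nu'\in\operatorname{supp}q$ that maximizes $G_{\nu\nu'}$. It is a neighbor of $\nu$ in the order of energies, so each index is chosen at most twice.

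Put $L_\nu=G_{\nu\nu'}+\log2$. Since $e^{-G}$ is the pseudohyperbolic metric, the discs $\{G(\cdot,z_\nu)>L_\nu\}$ are disjoint. Sweep each charge $q_\nu$ to the boundary of its disc. This preserves mutual energies and gives self-energy $L_\nu$. Positivity of Green energy yields
$$-\sum_{\nu\ne\mu}G_{\nu\mu}q_\nu q_\mu\le\sum_{\nu\in\operatorname{supp}q} L_\nu\le\sum|q_\nu|\,(2T+c_\nu|y_\nu-x_0|).$$
Thus $\log w\le\sum|q_\nu|(8T-|y_\nu-x_0|/T)$. The sum in the lemma is therefore at most $\prod_\nu(1+e^{9T+A-|y_\nu-x_0|/(2T)})$. Now apply (T1). ∎

Call a system *limit-periodic* if, for some $P$, there is a bijection $S$ of its solitons such that $y_{S\nu}=y_\nu+P$ and
$$\sup_{\nu,\ k\in2^a\mathbb Z}\big(|z_{S^k\nu}-z_\nu|+|\theta_{S^k\nu}-\theta_\nu|\big)\to0\qquad(a\to\infty).$$

**Lemma 5.** *The potential of a tame system satisfies (F2). If $Z$ is the closure of $\{z_\nu\}$, then $Z\subset\sigma(H_V)\subset Z\cup[R,\infty)$. Every limit of energies $z_\nu$ with $y_\nu\to+\infty$ lies in $\sigma_{\rm ess}(L_V)$. If the system is limit-periodic, so is $V$.*

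*Proof.* Freezing the solitons with $|y_\nu-x_0|>L$ gives a sum of the form (1), up to an exponential factor. By Lemma 4 and (F2), the corresponding potentials converge to $V$ locally with all derivatives. This gives (F2). Strong resolvent convergence gives the upper inclusion.

In the truncated system, $\int_{-\infty}^x\psi_\nu^2$ is the relative weight of the states with $s_\nu=1$. Apply Lemma 4 at the base points $y_\nu\pm a$. It shows that the eigenfunctions converge, along a subsequence, to a normalized eigenfunction of $H_V$ with
$$\int_{|x-y_\nu|>a}\psi_\nu^2\le C_Te^{-a/(2T)}.$$
This gives the lower inclusion, and it provides Weyl sequences for $L_V$.

By (T2), solitons at bounded distance have uniformly separated energies. So each weight depends uniformly continuously on the data. In the limit-periodic case, Lemma 4 and (3) then give $\sup_{k\in2^a\mathbb Z}\|V(\cdot+kP)-V\|_\infty\to0$. Hence $V$ is limit-periodic. ∎

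We also need an equidistribution condition. For a measure $\rho$, all $t$ and all bounded intervals $I$, it reads
$$\big|\#\{\nu:y_\nu\in I,\ z_\nu\le t\}-|I|\,\rho([0,t])\big|\le T\log(2+|I|).\tag{D}$$

## 4. Choosing energies in $E$

From now on assume (d). Let $E_0$ be the closed set of points all of whose neighborhoods meet $E$ in positive capacity.

**Lemma 6.** *Let $0<r_0<1/4$. There are a non-atomic measure $\mathfrak m$ with support $E_0$, a number $\lambda_*$, and a nonincreasing function $0<\varepsilon(z)\le r_0$ that is $O(z^{-N})$ for all $N$, with the following properties.*

1. *For $\varepsilon(z)\le r\le1$, we have $\int\log^+\frac r{|z-t|}\,d\mathfrak m(t)\le Cr$. If also $z\ge\lambda_*$, then $\mathfrak m([z,z+r])\ge r/4$.*
2. *The function $U(z)=\mathfrak m((-\infty,z])$ takes dyadic rational values off $E_0$.*

*Proof.* Partition a half-line $[\lambda_*,\infty)$ into intervals $I=[\lambda,\lambda+\lambda^{-N(\lambda)}]$. Let $N(\lambda)\uparrow\infty$ so slowly that $\operatorname{cap}(E\cap I)\ge|I|^2$ and $N(\lambda+5)\le N(\lambda)+1$. On each $I$, put $|I|$ times the equilibrium measure of $E\cap I$. Let $\varepsilon(z)^2$ be the largest length of an interval $I$ meeting $[z-1,\infty)$. If $\lambda_*$ is large, then $\varepsilon\le r_0$.

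For $\varepsilon^2\le t\le1$, the mass within distance $t$ of $z$ is at most $4t$. By Frostman's theorem, the intervals within distance $\varepsilon^2$ of $z$ contribute $O(\varepsilon^2\log(1/\varepsilon))$ to the integral. This proves the upper bound. The lower bound holds with $r-2\varepsilon^2\ge r/2$.

Add a sufficiently small multiple of the equilibrium measure of $E\cap(-\infty,\lambda_*+1]$. The support is now $E_0$.

Finally, compose $U$ with a homeomorphism of $[0,\infty)$ that has difference quotients in $[1/2,2]$ and sends the countably many gap values to dyadic rationals. Such a map is a limit of piecewise linear maps with slopes in $(1/2,2)$: treat the values one at a time, move each image slightly, and keep the earlier images fixed. ∎

Translate so that $E\subset[1,\infty)$.

For $k\in\mathbb Z$, let $k_0,k_1,\dots$ be its 2-adic digits. Put $\beta_i=k_i$ for even $i$ and $\beta_i=1-k_i$ for odd $i$. Define $v(k)=\sum\beta_i2^{-i-1}$, which is essentially the sequence in [Pö]. No $v(k)$ is a dyadic rational. Two values $v(k),v(k')$ lie in the same dyadic interval of length $2^{-a}$ exactly when $k\equiv k'\pmod{2^a}$. Moreover,
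$$\operatorname{dist}(v(k)-v(k'),\mathbb Z)\ge\frac1{16|k-k'|}\qquad(k\ne k').\tag{4}$$

To prove (4), suppose that the distance is less than $2^{-a}$. Then the first $a$ digits of the two values form equal or cyclically consecutive binary numbers. After possibly exchanging $k$ and $k'$, one of the following holds modulo $2^a$:

- $k-k'\equiv0$;
- $3(k-k')\equiv1$;
- $3(k-k')\equiv-5(-2)^j$, where $2^j$ divides $k-k'$.

In each case the two sides are different integers. Hence $2^a\le8|k-k'|$, and (4) follows.

A *tile* is a closed dyadic interval $J\subset[0,\infty)$ with $|J|\le1$. Its *span* is $U^{-1}(J)\cap[0,\infty)$. A soliton with tile $J$ and position $y$ receives the *label* $\min J+|J|\,v(\lfloor y\rfloor)$. Its energy is the unique point of $E_0$ at which $U$ equals this label.

A *train* consists of the solitons with one tile $J$ and positions $y_0+P\mathbb Z$, where $P$ is a power of 3. An *array* is a family of trains such that:

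- distinct tiles have disjoint interiors;
- bounded sets meet only finitely many tiles;
- solitons with the same tile have different values of $\lfloor y\rfloor$.

The energies along a train are limit-periodic in the sense of Section 3. Indeed, $U^{-1}$ jumps only at dyadic rationals. So the preimages of small open dyadic subintervals of $J$ have uniformly small diameter.

**Lemma 7.** *Every array has the following properties.*

- (E1) *The energies are distinct, and each lies in the span of its tile.*
- (E2) *Each train satisfies (D) with an absolute constant and $\rho=\mathfrak m|_{U^{-1}(J)}/(P|J|)$.*
- (E3) *Among solitons whose tiles have length at least $d$, if $y_\nu\in I$ and $\varepsilon(z_\nu)\le r\le1$, then*
$$\sum_{\mu\ne\nu,\ y_\mu\in I}\log^+\frac r{|z_\nu-z_\mu|}\le C\,\frac rd\,(1+|I|).$$

*Suppose that the tiles cover $[0,\infty)$, and let $X=\{x_1,x_2,\dots\}\subset[0,\infty)\setminus E_0$. Then each $x_i$ can be substituted for the energy of one soliton, at a position $Y_i\ge i$, so that (E1)–(E3) still hold with absolute constants.*

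*Proof.* Since $P$ is odd, any $2^a$ consecutive members of a train have one label in each of the $2^a$ equal parts of $J$. Splitting a run of members into blocks of distinct dyadic lengths gives (E2).

By (4), the labels of any two solitons differ by at least
$$\frac{\min(|J_\nu|,|J_\mu|)}{16(1+|y_\nu-y_\mu|)}.\tag{5}$$
This gives (E1).

The labels in (E3) are separated by $\eta=d/(16(1+|I|))$. For each $\mu$, take the interval of length $\eta$ adjacent to its label, on the side of the label of $\nu$. The term for $\mu$ is at most the average of $\log^+(r/|z_\nu-U^{-1}(\cdot)|)$ over this interval. These intervals are disjoint, so Lemma 6 gives (E3).

For the substitutions, define
$$e_i=\log^+\frac1{\operatorname{dist}(x_i,E_0\cup\{x_1,\dots,x_{i-1}\})},\qquad L_i=\frac{i\max_{j\le i}e_j}{\min_{j\le i}\varepsilon(x_j+1)}.$$
In a train whose span contains $x_i$, choose a member at a position $Y_i\ge2Y_{i-1}+L_i+1$, where $Y_0=0$. Give it energy $x_i$ and label $U(x_i)$. Choose it with its original label so close to $U(x_i)$ that (5), with 32 in place of 16, still holds against all solitons within distance $L_i$ in position and 2 in energy. This is possible because only finitely many tiles are involved.

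Property (E1) persists. So does (E2), since $I$ contains $O(\log(2+|I|))$ of the positions $Y_i$.

For (E3), let $i$ be the largest index with $Y_i\in I$. If $|I|<L_i$, this is the only substitution in $I$, and the previous proof applies. Otherwise, every term involving a substituted soliton is at most $(r/d)|I|/i$. Remove the at most $i$ terms with substituted $\mu$. If $\nu$ is substituted, also remove the nearest unsubstituted energy on each side of $z_\nu$. The previous proof applies to the remaining terms. ∎

## 5. A finite-gap model with random phases

Let $T$ be large, and put $\ell=T^{1000}$ and $h=\log^2\ell$. A quantity is *negligible* if it is $O(\ell^{-N})$ for every $N$. We write $\simeq$ for equality up to a negligible error.

Suppose that $R+4\le R'\le T$ and $\ell\sqrt{R'-R}=g-\frac12$ for an integer $g$. Primes refer to the threshold $R'$; they never denote derivatives. Put $\mathcal I=[0,R-1/T]$ and
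$$F=\{R+k^2:\ k\ge0,\ |\sin\pi\ell k|\le e^{-h}\}\cup[R',\infty).$$
This set consists of $[R',\infty)$ and $g\le2\ell\sqrt T$ bands $F_j$ of length at most $e^{-h}$. The band $F_j$ contains $\lambda_j=R+(j/\ell)^2$, for $0\le j<g$. The points $\lambda_j$ are $\ell^{-2}$-separated, and $\lambda_{g-1}<R'-3/(2\ell)$.

Let $\Gamma$ and $M$ be the Green and Martin functions of $\mathbb C\setminus F$. Let $u_j(z)$ be the harmonic measure of $F_j$, and let $\omega^0_j$ be the Riesz mass of $M$ on $F_j$. As $z\to-\infty$,
$$\sqrt{-z}\,\Gamma(z,\cdot)\to2M,\qquad\sqrt{-z}\,u(z)\to2\omega^0.\tag{6}$$
Put $\mathcal C_{ij}=\frac1{2\pi}\int\nabla u_i\cdot\nabla u_j$ and $Q=\mathcal C^{-1}$, and write $Q[n]=n\cdot Qn$. Finally, put $b_j(z)=G'(\lambda_j,z)$.

**Lemma 8.**

1. *For all $z$ and all $t\in\mathcal I$,*
$$0\le M-\kappa\le h/\ell,\qquad0\le(\Gamma-G)(z,t)\le Th/\ell,\qquad|\partial_t(\Gamma-G)(z,t)|\le CT^2h/\ell.$$
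2. *For $|z|\le2T$, we have $M(z)\ge cT^{-1/2}\min(1,\operatorname{dist}(z,F))$. Also $\ell^{-5/2}\le\omega_j^0\le4/\ell$.*
3. *We have $1\le Q\le\ell^2$ as a quadratic form, $Q_{jj}\ge h/2$, $Q_{ij}\simeq G'(\lambda_i,\lambda_j)$ for $i\ne j$, and $(Q\omega^0)_j\simeq\kappa'(\lambda_j)$. If $z,t\in[0,R']$ are at distance at least $e^{-h/2}$ from all $\lambda_j$, then*
$$Qu(z)\simeq b(z),\qquad(G'-\Gamma)(z,t)\simeq u(z)\cdot Qu(t),\qquad(\kappa'-M)(z)\simeq u(z)\cdot Q\omega^0.$$
4. *We have $4Q[\omega^0]=R'-R+O(Th/\ell)$.*

*Proof.* (1) By the maximum principle,
$$\kappa\le M\le(\pi\ell)^{-1}\operatorname{Re}\operatorname{arccosh}\big(e^h\sin\pi\ell\sqrt{z-R}\big).$$
So $M-\kappa\le h/\ell$ on $[R,\infty)$, and hence everywhere.

Let $t\in\mathbb C$ be within $1/(2T)$ of $\mathcal I$. On the circle $|z-t|=1/(4T)$, we have $\Gamma\le G'\le C\log T$ and $M\ge\frac12T^{-1/2}$. Hence $\Gamma(\cdot,t)\le TM$ outside this circle. The bound on $\Gamma-G$ follows on $[R,\infty)$, and then everywhere. The derivative bound follows from harmonicity in $t$.

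(2) The first bound follows from $M\ge\kappa\ge cT^{-1/2}|\operatorname{Im}z|$ and Harnack's inequality. Thus $cT^{-1/2}\ell^{-2}\le M\le2h/\ell$ on the circle $|z-\lambda_j|=\ell^{-2}/2$. The harmonic measure of this circle in the disc minus $F_j$ has Riesz mass between $1/(3h)$ and $2/h$ on $F_j$. Comparing $M$ with it gives the bounds on $\omega_j^0$.

(3) The functions $u_k$, $(G'-\Gamma)(\cdot,t)$ and $\kappa'-M$ are $G'$-potentials of measures on the bands. Their masses on $F_j$ are $\mathcal C_{jk}$, $u_j(t)$ and $\omega^0_j$, respectively. The last two measures are positive. The first has total variation at most $2\mathcal C_{kk}$, which is $O(1/h)$ by the Dirichlet principle. In particular, $Q\ge1$.

Let $\pi_i$ be the $G'$-equilibrium probability measure of $F_i$, and let $\tilde Q_{ij}$ be the mutual energies of these measures. Then $2h/3\le\tilde Q_{ii}\le3h$, and $\tilde Q_{ij}\simeq G'(\lambda_i,\lambda_j)$ for $i\neq j$. On $F_j$, the potential of $\pi_i$ is $\simeq\tilde Q_{ij}$.

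Integrating the three potentials against $\pi_i$ gives
$$\tilde Q\mathcal C\simeq1,\qquad\tilde Qu(t)\simeq b(t),\qquad(\tilde Q\omega^0)_i\simeq\kappa'(\lambda_i).$$
Thus $Q\simeq\tilde Q$. Evaluating the last two potentials at $z$ gives the remaining formulas.

(4) As $z\to-\infty$, the function $\sqrt{-z}(\kappa'-\kappa)$ tends to $(R'-R)/2$. The function $\sqrt{-z}(\kappa'-M)$ tends to a limit $\simeq2Q[\omega^0]$. Finally, $M-\kappa$ is at most $h/\ell$ times the harmonic measure of $[R,R']$ in $\mathbb C\setminus[R,\infty)$, and that harmonic measure is $O(\sqrt{T/|z|})$. ∎

Define the $\mathbb Z^g$-periodic function
$$f(\alpha)=\log\sum_{n\in\mathbb Z^g}e^{-Q[n-\alpha]}.$$

**Lemma 9.** *Let $\alpha$ be uniformly distributed in $\mathbb R^g/\mathbb Z^g$. There are random points $\zeta_j\in[R,R']$ and signs $\epsilon_j$, for $0\le j<g$, such that for $z<R$,*
$$f(\alpha+\tfrac12u(z))-f(\alpha-\tfrac12u(z))=\sum_j\epsilon_j\Gamma(z,\zeta_j),\qquad\omega^0\cdot\nabla f(\alpha)=\sum_j\epsilon_jM(\zeta_j).$$
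*Conditionally on the points, the signs are independent and fair.*

*Proof.* The double of $\mathbb C\setminus F$ is a hyperelliptic surface of genus $g$. Its Abel map based at infinity is $\mathcal A=\pm\frac12(u+i\tilde u)$ on the two sheets, where the harmonic conjugate $\tilde u$ vanishes on $(-\infty,R)$. The period lattice is $\mathbb Z^g+i\pi\mathcal C\mathbb Z^g$. By Poisson summation, $e^f$ is a constant multiple of the Riemann theta function
$$\vartheta(\alpha)=\sum_{n\in\mathbb Z^g}e^{-\pi^2n\cdot\mathcal Cn+2\pi in\cdot\alpha}.$$

We use the classical real form of Jacobi inversion [BBEIM, Chapters 2–3]. For real $\alpha$, the function $\vartheta(\alpha-\mathcal A(p))$ has exactly $g$ zeros $p_j$, one on the circle over each bounded gap. Moreover, $\alpha=\sum\mathcal A(p_j)+\text{const}$, and this map is a diffeomorphism from the product of the circles onto the torus.

Let $\zeta_j$ be the projection of $p_j$. In the coordinates $\zeta_j$, Haar measure has density $2^{-g}|\det(\partial_zu_i(\zeta_j))|$. This does not depend on the sheets. So the sheets are conditionally independent and fair.

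The function $\log|\vartheta(\alpha+\mathcal A)/\vartheta(\alpha-\mathcal A)|$ is single-valued because $\alpha$ is real. It is odd under exchange of the sheets and even under conjugation, so it vanishes on $F$. On the first sheet it is harmonic except for a logarithmic pole at each $\zeta_j$. The sign $\epsilon_j$ of this pole is determined by the sheet of $p_j$. This proves the first formula. The second follows from (6). ∎

**Lemma 10.** *Let $\Lambda=\ell^{200}$, and let $\omega\in\Lambda^{-1}\mathbb Z^g$ satisfy $|\omega|\le1$. Let $\mathcal B$ be the set of vectors*
$$x\omega+\xi\omega^0-p^*u(z^*)-\int u\,dp,$$
*where $x\in\mathbb R$, $|\xi|\le1$, $|p^*|\le1$, $z^*\in[0,R']$, and $p$ is a signed measure on $\mathcal I$ of total variation at most $\ell^{201}$. There is an $\alpha$ such that, for all $\beta\in\alpha+\mathcal B$ and $z\in\mathcal I$,*
$$|f(\beta\pm u(z))-f(\beta)|\le\ell^{-1/3},\qquad|\omega^0\cdot\nabla f(\beta)|\le\ell^{-1/3}.$$

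*Proof.* Fix $\beta-\alpha$ and $z$. The sums in Lemma 9 have $g$ terms, each of size at most $Th/\ell$. By Hoeffding's inequality, the required bounds hold with $\frac12\ell^{-1/3}$, except with probability $\exp(-\ell^{1/4})$.

Since $1\le Q\le\ell^2$, the first two derivatives of $f$ are at most $\ell^C$. It therefore suffices to test $\ell^{-C}$-nets of $u(\mathcal I)$ and of $\mathcal B$ modulo $\mathbb Z^g$.

The closed curve $x\omega$ has length at most $\Lambda$. The curve $u([0,R'])$ has length $O(g^2)$, because each $u_j$ takes values in $[0,1]$ and has $O(g)$ intervals of monotonicity.

To treat $\int u\,dp$, divide $\mathcal I$ into $4T^2$ equal intervals. On each, approximate $u$ by a Taylor polynomial of degree $C\log\ell$. To the required accuracy, the vectors $\int u\,dp$ then lie in a ball of radius $\ell^C$ in a space of dimension $CT^2\log\ell$.

The nets thus have $\exp(CT^2\log^2\ell)$ points. A union bound completes the proof. ∎

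## 6. The construction

### 6.1. Parameters and the first system

Apply Lemma 6 with a small absolute constant $r_0$. Let $T_1$ be a large power of 3, and put
$$\ell_n=T_n^{1000},\qquad T_{n+1}=\ell_n^{1000},\qquad\delta_1=1,\qquad\delta_{n+1}=1/\ell_n.$$
Let $R_1$ be the least integer with $R_1\ge\lambda_*+5$ and $\varepsilon(R_1-5)\le1/T_2$. Let $R_{n+1}$ be the least number such that
$$R_{n+1}\ge R_n+4,\qquad\ell_n\sqrt{R_{n+1}-R_n}\in\mathbb Z+\tfrac12,\qquad\varepsilon(R_{n+1}-5)\le1/T_{n+2}.$$
Because $\varepsilon$ decreases faster than every power,
$$R_{n+1}=T_n^{o(1)}.\tag{7}$$
For large $T_1$ we also have $R_1\le T_1^{1/100}$, and $R_{n+1}\le T_n$ for all $n$.

We construct limit-periodic systems $\mathcal S_n$ with threshold $R_n$ that are $T_n$-tame and satisfy (D) with constant $T_n$. Their solitons form increasing arrays, with periods at most $T_n$ and tiles of length at least $1/T_n$. The tiles fill an interval $[0,B_n]$, where
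$$U(R_n-\delta_n)<B_n<U(R_n-\delta_n/2).\tag{8}$$

For $\mathcal S_1$, let $B_1$ be the largest multiple of $1/16$ below $U(R_1-\frac12)$. Divide $[0,B_1]$ into $O(R_1)$ tiles of length $1/16$. Give each tile a train with positions $T_1\mathbb Z$ and phases zero.

We have $G(z,t)\le\log(4R_1/r_0)+\log^+(r_0/|z-t|)$. So (E3) bounds the sum in (T2) by $|I|/50+T_1$. Thus (T2) holds with $c_\nu=1/2$. The other requirements are immediate.

Now let $\mathcal S=\mathcal S_n$ be given, and drop the index $n$. Call its solitons *old*. We use Section 5 with $R'=R_{n+1}$, and put
$$W=\ell^{80},\quad\Lambda=\ell^{200},\quad P=\ell^{700},\quad d_1=\ell^{-300},\quad r=\ell^{-700}.$$
Let $d$ be the power of 2 in $[\ell^{-400},2\ell^{-400})$.

For a kernel $K$, write $K\rho(z)=\int K(z,t)\,d\rho(t)$ and $K[p]=\iint K\,dp\,dp$. Put $D=G'-G$. On $\mathcal I\times\mathcal I$ this kernel is smooth and nonnegative. Its supremum and its variation in each variable are $O(\log T)$.

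### 6.2. The densities of the new solitons

Put $\gamma=\kappa-G\rho$ and $\gamma'=M-\Gamma\rho$. Averaging (T2) over long intervals gives $G\rho(z_\nu)\le\kappa_\nu-1/T$. By lower semicontinuity of $G\rho$, we get $\gamma\ge1/T$ on $\operatorname{supp}\rho$. Since $\rho$ has mass at most $T$, Lemma 8 gives
$$|\gamma'-\gamma|\le\ell^{-9/10}.\tag{9}$$
Hence $\Gamma\rho\le(1-T^{-2})M$ on $\operatorname{supp}\rho$. By the domination principle this holds everywhere, so
$$\gamma'\ge T^{-2}M.\tag{10}$$

The Riesz masses of $\gamma'$ on the bands form the vector $\omega^0-\int u\,d\rho$. By (10), its entries lie between $T^{-2}\omega_j^0$ and $\omega_j^0$. Round this vector to $\omega\in\Lambda^{-1}\mathbb Z^g$. Then $\ell^{-3}\le\omega_j\le5/\ell$, and Lemma 8 gives
$$\kappa'(\lambda_j)-G'\rho(\lambda_j)=(Q\omega)_j+O(\ell^{-197}),\tag{11}$$
$$\kappa'(z)-G'\rho(z)-b(z)\cdot\omega=\gamma'(z)+O(\ell^{-197}).\tag{12}$$
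In (12), $z$ is at distance at least $e^{-h/2}$ from all $\lambda_j$.

Choose $\alpha$ by Lemma 10, and put $a(y)=\alpha+y\omega$.

### 6.3. The new system

Let $B'$ be the largest multiple of $d$ below $U(R'-1/(2\ell))$. Then (8) holds at the next level. Divide $[B,B']$ into tiles of length $d$. There are at most $\ell^{401}$ of them. Their spans have length at most $4d$ and lie in $[R-\delta,R'-1/(2\ell)]$. Call a tile *near $\lambda_j$* if its span meets $[\lambda_j-d_1,\lambda_j+d_1]$.

We add two kinds of solitons.

**Rows.** Row $j$ has positions $y_{j,i}=(i-\frac12-\alpha_j)/\omega_j$, for $i\in\mathbb Z$. This set is $P$-periodic, and we assign tiles $P$-periodically. In $[0,P/2)$, use a tile whose span contains $\lambda_j$. In $[P/2,P)$, use tiles near $\lambda_j$, each at least once.

**Probes.** Number the remaining tiles $i=1,2,\dots$. Give the $i$-th a train with positions $10\Lambda i+P\mathbb Z$.

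The result is an array that uses every tile. The energies in row $j$ are within $2d_1$ of $\lambda_j$. At positions within $4\Lambda$ of a probe, they are within $4d$ of $\lambda_j$. Probe energies are at distance at least $d_1$ from all $\lambda_j$.

By (E3), any pair containing a new soliton satisfies
$$G'_{\nu\mu}\le C\log\ell+C\ell^{-300}|y_\nu-y_\mu|.\tag{13}$$

Let $\chi_\mu(y)$ be the average of $s_\mu^t$ over $|t-y|\le\Lambda/2$. Put $e_\mu(y)=\chi_\mu(y)-s^y_\mu$. Probes receive phase zero. The other phases are
$$\theta'_\nu=\theta_\nu+\sum_{\mu\ne\nu\text{ old}}D_{\nu\mu}e_\mu(y_\nu)+\sum_{\mu\text{ new}}G'_{\nu\mu}e_\mu(y_\nu)\qquad(\nu\text{ old}),$$
$$\theta'_\nu=\sum_{\mu\notin\text{row }j}G'_{\nu\mu}e_\mu(y_\nu)\qquad(\nu\in\text{row }j).$$
Their effect is to replace $s_\mu^{y_\nu}$ by $\chi_\mu(y_\nu)$ in the corresponding terms of $\Phi'_\nu$. This defines the system $\mathcal S'$.

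We record three averaging formulas. For a function $K$ on $\mathcal I$, let $\|K\|$ be its supremum norm plus its variation. By (D), the sum of $K(z_\mu)$ over the old solitons in $I$ is $|I|\int K\,d\rho+O(T\|K\|\log(2+|I|))$. Averaging gives
$$\sum_{\rm old}K(z_\mu)e_\mu(y)=O(T\|K\|\log\ell),\tag{14}$$
$$\sum_{\rm old}K(z_\mu)\big(\chi_\mu(x)-\chi_\mu(y)\big)=(x-y)\Big(\int K\,d\rho+O\Big(\frac{T\|K\|\log\ell}\Lambda\Big)\Big).\tag{15}$$

Define the *charge* of row $j$ by $n_j(s)=\sum_{i\ge1}s_{j,i}-\sum_{i\le0}(1-s_{j,i})$. Then $n_j(s^y)=\lceil a_j(y)-\frac12\rceil$. Since $\Lambda\omega_j$ is an integer,
$$\sum_{\mu\in\text{row }j}\big(s_\mu-\chi_\mu(y)\big)=n_j(s)-a_j(y).\tag{16}$$

### 6.4. Tameness

**Lemma 11.** *The system $\mathcal S'$ is $\ell^{12}$-tame and limit-periodic. It satisfies (D) with constant $\ell^{1000}$.*

*Proof.* By (13), (14) and (16), each row contributes $O(\log\ell)$ to $\theta'_\nu$. So does the at most one probe in range. The old solitons contribute $O(T\log^2\ell)$. Thus $|\theta'_\nu|\le\ell^2$. A unit interval contains at most $\ell^2$ positions, so (T1) holds.

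For (T2), write $G'(z,t)=G_r(z,t)+\log^+(r/|z-t|)$ for pairs containing a new soliton. The kernel $G_r\le G'$ has supremum and variation $O(\log\ell)$. The contributions to the sum over $I\ni y_\nu$ are as follows.

- By (E3), the $\log^+$ terms total $O(\ell^{-300}(1+|I|))$.
- The probes contribute $O((1+|I|/\Lambda)\log\ell)$.
- Row $j$ has at most $\omega_j|I|+1$ terms, each $O(\log\ell)$. If $|z_\nu-\lambda_j|\ge\ell^{-10}$, each is at most $b_j(z_\nu)+\ell^{-200}$.
- If $\nu$ is new, the old solitons contribute at most $(G'\rho(z_\nu)+\ell^{-20})|I|+\ell$, by (D).
- If $\nu$ is old, they contribute at most $(\kappa_\nu-c_\nu+D\rho(z_\nu)+\ell^{-20})|I|+\ell$, by (T2) and (D).

The total is at most $(\kappa'_\nu-c'_\nu)|I|+\ell^2$, with $c'_\nu$ chosen as follows.

For old $\nu$, (9) and (12) allow $c'_\nu=c_\nu-\ell^{-1/2}$.

For new $\nu$, we may take $c'_\nu=\ell^{-11}$. If $z_\nu$ is at distance at least $\ell^{-10}$ from all $\lambda_j$, this follows from (10), (12) and Lemma 8(2). If $|z_\nu-\lambda_j|<\ell^{-10}$, then (11) leaves the margin
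$$\omega_j(Q_{jj}-C\log\ell)-O(\ell^{-7})\ge\ell^{-3}.$$

The second inequality in (T2) follows from (13) for pairs containing a new soliton. For old pairs it follows from $c'_\nu-\ell^{-12}\ge c_\nu-1/T$.

We added at most $\ell^{702}$ trains, so (E2) gives (D). The phase corrections are uniformly continuous functions of the energies within a fixed distance. Hence limit-periodicity persists. ∎

We may therefore take $\mathcal S_{n+1}=\mathcal S'$.

### 6.5. The potential changes little

**Lemma 12.** *For every $j\ge0$, we have $\|\partial_x^j(V'-V)\|_\infty\le C_j\,\delta^{1/4}(R')^{1+j/2}$.*

*Proof.* Fix $x_0$, and write $x=x_0+\xi$ with $|\xi|\le1$. At most one probe lies within $2\Lambda$ of $x_0$. Mark its data with a star, and put $p^*=s^*-\chi^*(x_0)\in[-1,1]$. If there is no such probe, omit all starred terms.

From now on, $q$ refers only to the old solitons, and we identify it with the measure $\sum q_\nu\delta_{z_\nu}$. Call a state *local* if:

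- $\|q\|\le\ell^{70}$;
- its rows agree with $s^{x_0}$ outside $|y-x_0|\le W$;
- all unstarred probes agree with $s^{x_0}$.

By Lemmas 4 and 11, the other states have negligible total weight. Since $\tau'\ge1$, we may discard them.

For a local state, put $m=n(s)-a(x_0)$ and
$$p_\mu=s_\mu-\chi_\mu(x_0),\qquad p=\sum_{\rm old}p_\mu\delta_{z_\mu},\qquad\eta=\int u\,dp+p^*u(z^*)-\xi\omega^0.$$

*Step 1: the effect of changing one soliton.* Let $|y_\nu-x_0|\le W$. For old $\nu$, formulas (12), (15) and (16) give, at $x=x_0$,
$$\Phi'_\nu=\Phi_\nu+(x_0-y_\nu)(\gamma'-\gamma)(z_\nu)-\sum_{\mu\ne\nu\text{ old}}D_{\nu\mu}p_\mu-b(z_\nu)\cdot m-p^*G'(z^*,z_\nu)+O(\ell^{-90}).$$
For $\nu=(j,i)$, formulas (11), (15) and (16) give
$$\begin{aligned}\Phi'_\nu={}&Q_{jj}\big(a_j(x_0)-i+\tfrac12\big)-\sum_{k\ne j}Q_{jk}m_k-\int b_j\,dp-p^*b_j(z^*)\\&-\sum_{\mu\in\text{row }j,\ \mu\ne\nu}G'_{\nu\mu}(s_\mu-s_\mu^{y_\nu})+O(\ell^{-90}).\end{aligned}$$

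The errors have three sources. Averaging, rounding and freezing $\chi^*$ at $x_0$ cost $O(\ell^3W/\Lambda)$. Replacing row energies by the $\lambda_j$ costs $O(\ell^5\Lambda d_1)$ in the terms without the probe. In the term with the probe, it costs $O(d/d_1)$.

*Step 2: the weights.* An *inversion* in row $j$ is a pair $i<i'$ with $s_{j,i}=0$ and $s_{j,i'}=1$. Let $\iota_j$ be the number of inversions. Raising $s_{j,i}$ changes $\iota_j$ by $i-1-n_j$. It therefore changes $-Q_{jj}(m_j^2+2\iota_j)$ by $2Q_{jj}(a_j(x_0)-i+\frac12)$.

For old $\nu$ in the window, $p_\nu=\pm\frac12+O(W/\Lambda)$. So raising $s_\nu$ changes the diagonal part of $D[p]$ by only $O(\ell^{-90})$.

Write $\equiv$ for equality up to three kinds of terms: $O(\ell^{-1})$, a constant depending only on $s^*$, and a multiple of $\xi$ independent of the state. Put
$$\Delta=2\sum_{\rm old} q_\nu(x_0-y_\nu)(\gamma'-\gamma)(z_\nu).$$
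We claim that
$$\begin{aligned}\log w'(s,x)\equiv{}&\log w(s,x)+\Delta-D[p]-2p^*\!\int G'(z^*,\cdot)\,dq+2\xi\Big(\int(\kappa'-\kappa)\,dp+p^*\kappa'(z^*)\Big)\\&-Q[m]-2m\cdot Q\eta-2\sum_j\ \sum_{\text{inversions }(\nu,\mu)\text{ in row }j}(Q_{jj}-G'_{\nu\mu}).\end{aligned}\tag{17}$$

At $\xi=0$, Step 1 and $Qu\simeq b$ show that raising an old or row soliton changes both sides equally, up to $O(\ell^{-90})$. For fixed $s^*$, any local state is reached by at most $\ell^{83}$ changes. The dependence on $\xi$ is also correct, because $\partial_x\log w'=2\sum\kappa'_\nu(s_\nu-s_\nu^{x_0})$ and $(Q\omega^0)_j\simeq\kappa'(\lambda_j)$. This proves (17).

*Step 3: summing over the rows.* By (13), each inversion costs at least $h/2$. Row states with a given charge and $\iota$ inversions correspond to partitions of $\iota$, so there are at most $2^\iota$ of them. Thus states with inversions make a negligible relative contribution.

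Next, $-Q[m]-2m\cdot Q\eta=Q[\eta]-Q[m+\eta]$. By (14), $|\eta_j|\le\ell^{71}$, whereas the window permits all charges with $|m_j|\le\ell^{76}$. Since $1\le Q\le\ell^2$, we may extend the sum to all $n\in\mathbb Z^g$ with negligible relative error. Summing over the rows thus replaces the second line of (17) by
$$Q[\eta]+f(a(x_0)-\eta).$$

Expand $Q[\eta]$ using Lemma 8(3). The logarithm of the summed weight is then
$$\equiv\log w(s,x)-2p^*\!\int G(z^*,\cdot)\,dq+\xi^2Q[\omega^0]+2\xi p^*M(z^*)+\mathcal E,\tag{18}$$
where
$$\mathcal E=f(a(x_0)-\eta)+\Delta-(\Gamma-G)[p]-2p^*\!\int(\Gamma-G)(z^*,\cdot)\,dq+2\xi\!\int(M-\kappa)\,dq.$$

The quantity $\mathcal E$ differs from its value at $q=0$, $\xi=0$ by $O(\ell^{-1/3}(1+\|q\|))$. For the first term, apply Lemma 10 once for each charge of $q$ and once for $\xi$. For the other terms, use (9), (14), Lemma 8(1) and $|q|^2\le CT\|q\|$.

*Step 4: summing over the old solitons.* Freeze the old solitons outside the window $|y-x_0|\le W$. Inside it, $G(z^*,z_\nu)\le C\log\ell$ by (13). Put $\tilde w=w\exp(-2p^*\int G(z^*,\cdot)\,dq)$. Lemma 4 gives
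$$1\le\sum\tilde w\le\sum\tilde w\,e^{\|q\|/(2T)}\le e^{CT^4}.$$
The restriction $\|q\|\le\ell^{70}$ therefore has negligible effect. By Jensen's inequality, the error from $\mathcal E$ changes $\log\sum\tilde w$ by $O(T^5\ell^{-1/3})=O(\ell^{-1/4})$.

Up to a constant factor, $\sum\tilde w$ is the function $\tau_{z^*,p^*}$ of the truncated old system. Since $z^*\ge R-\delta$, we have $\kappa(z^*)\le\sqrt\delta$. So (2) and Lemma 4 give
$$\log\sum\tilde w=\log\tau(x)+\text{const}+O(\sqrt\delta).$$
Also $M(z^*)\le\sqrt\delta+h/\ell$, and $\ell^{-1/4}\le\sqrt\delta$.

Insert these estimates and Lemma 8(4) into (18), and sum over $s^*$. We find constants $A_0,A_1$ such that
$$\phi:=\log\tau'-\log\tau-A_0-A_1\xi-\tfrac14(R'-R)\xi^2=O(\sqrt\delta)\qquad(|\xi|\le1).$$
Finally, $V'-V=-2\partial_x^2\phi$. The lemma now follows from (F2) and (3). ∎

## 7. Completion of the proofs

For $n\ge2$ we have $\delta_n=T_n^{-1/1000}$. By (7) and Lemma 12, the potentials $V_n$ converge uniformly, with all derivatives, to some $V\in C_b^\infty$. Since $R_n\to\infty$, Lemma 5 shows that $\sigma(H_V)$ is the closure of the set of all energies used.

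**Proof of Theorem 2.** The tiles cover $[0,\infty)$, so (E2) shows that this closure is $E_0$. Under the hypothesis of the theorem, $E_0=E$. Each $V_n$ is limit-periodic, and hence so is $V$. ∎

**Proof of Theorem 1.** It remains to derive (a) and (b) from (d). Use Lemma 7 to substitute a countable set $X\subset[0,\infty)\setminus E_0$ into the complete array. Then repeat Section 6 with the modified energies.

The measures $\rho$ do not change. So we may keep the same $\omega$, $\alpha$, positions and tiles. Apart from limit-periodicity, the proof used only (E1)–(E3). We obtain $V\in C_b^\infty$ with $\sigma(H_V)=E_0\cup\overline X$.

For (a), take $X$ to be a countable dense subset of $E\setminus E_0$.

For (b), take $X$ whose set of accumulation points is $\overline{E\setminus E_0}$. Then the points of $\sigma(H_V)\setminus E$ are isolated, so $\sigma_{\rm ess}(L_V)\subset\sigma_{\rm ess}(H_V)\subset E$. Conversely, each $\lambda\in E$ is a limit of energies $z_\nu$ with $y_\nu\to+\infty$. By Lemma 5, $\lambda\in\sigma_{\rm ess}(L_{V_n})$ for all large $n$. Hence $\lambda\in\sigma_{\rm ess}(L_V)$. ∎

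**Finite smoothness.** If (d) holds for one large $N$, Lemma 6 holds with $\varepsilon(z)=O(z^{-N/2})$. Then (7) becomes $R_{n+1}\le T_n^{C/N}$. Lemma 12 gives convergence of $s$ derivatives once $N\ge C(s+1)$.

**Proof of Corollary 3.** Let $K\subset[0,1]$ be the symmetric Cantor set whose $n$-th generation has $2^n$ intervals of length
$$l_n=4^{-n}\exp\Big(-\sum_{i=1}^n2^i/i^2\Big).$$
Since $\sum2^{-n}\log(1/l_n)<\infty$, its natural measure has bounded potential. Thus every portion of $K$ has positive capacity. Its covering numbers satisfy the stated bound.

Let $E$ be the union of affine copies of $K$ on the intervals $[\log m,\log(m+1)]$, for $m\ge1$. Weight their natural measures by the lengths of these intervals. The normalized restriction of the resulting measure to $[\lambda,\lambda+\lambda^{-N}]$ has energy $N\log\lambda+O(1)$. So (d) holds, and Theorem 2 applies.

Conversely, a compact set with covering numbers $O(\log\frac1\epsilon)$ has finite logarithmic Hausdorff measure and is therefore polar [Ca]. By [EL], the spectrum of a bounded potential is not polar. ∎
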